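# Tameness of the Selberg Zeta function and of the spectrum for degenerating hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact description of the Selberg Zeta function near a surface with pinched geodesics. After their Euler factors are removed, it is a polynomial in the powers $\ell_i^{2s-1}$. The coefficients are Borel summable in the lengths $\ell_i$ and holomorphic in $e^{-2\pi^2/\ell_i}$. We then construct an o-minimal structure in which the Zeta function, the determinant of the Laplacian, each eigenvalue and its eigenfunctions are definable up to the boundary of moduli space. This yields finiteness theorems without any assumption on the injectivity radius.

## 0 Introduction

Fix a decomposition of an oriented surface of finite type into pairs of pants, with curves $c_1,\dots,c_d$. Lengths $\ell_i>0$ and twists $\tau_i$ determine a complete hyperbolic surface $X(\ell,\tau)$, with a funnel attached to each boundary curve. Twists are normalised so that a Dehn twist adds $1$. The parameters range over a box
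$$\Pi_L=\{(\ell,\tau):0<\ell_i\le L,\ |\tau_i|\le1\}.$$
The surfaces degenerate at the points of $\bar\Pi_L$ where some lengths vanish. By a theorem of Bers, finitely many such boxes cover the moduli space $\mathcal M_g$ of closed surfaces of genus $g$.

The Selberg Zeta function is the continuation of
$$Z(s)=\prod_cZ_c(s),\qquad Z_c(s)=\prod_{k\ge0}\bigl(1-e^{-(s+k)\ell(c)}\bigr)^2,$$
where $c$ runs through the unoriented primitive closed geodesics. Wolpert [Wo] and Hejhal [He] began the study of its degeneration. Schulze [Sc] proved Wolpert's conjecture that $Z/\prod Z_{c_i}$ is continuous on $\bar\Pi_L$ for $\operatorname{Re}s>1/2$.

Later work has produced asymptotic expansions, for instance for the hyperbolic and Weil–Petersson metrics [MS, MZ]. Anghel, Moroianu and Stan [AMS] obtained an expansion to order $\ell^4\log\ell$ for a derivative of the logarithm of the spin Zeta function, when the limiting spectrum is discrete. Even a complete expansion says nothing about exponentially small quantities. It cannot exclude, for example, that two eigenvalues cross infinitely often as one geodesic shrinks.

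Our first result is a formula without remainder, valid on and across the critical axis. Put $q_i=e^{-2\pi^2/\ell_i}$. In section 3 we prove:

**Theorem.** *Let $P\in\bar\Pi_L$, let $I$ index the lengths that vanish at $P$, and let $s$ range over a compact subset of $\{\operatorname{Re}s>0\}$. Near $P$,*
$$\frac{Z(s)}{\prod_{i=1}^dZ_{c_i}(s)}=\frac1{(\sin2\pi s)^M}\sum_{|\nu|\le M}F_\nu\bigl(s;\ell,\tau,(q_i)_{i\in I}\bigr)\prod_{i\in I}\ell_i^{(2s-1)\nu_i}. \tag{0.1}$$
*The $F_\nu$ are summable in $(\ell_i)_{i\in I}$, in the sense of definition 2.1, and holomorphic in all other variables. In particular they are determined by their Taylor series.*

An expansion of the real field is *o-minimal* if every definable subset of $\mathbb R$ is a finite union of points and intervals. Definable sets then share the finiteness properties of semialgebraic sets [vdD]. For a closed surface, let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of the Laplacian. Sections 4 and 5 prove our main result.

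**Theorem.** *There is an o-minimal expansion $\mathcal R$ of $\mathbb R_{\mathrm{an},\exp}$ with the following properties on every box $\Pi_L$.*

1. *The function $(\ell,\tau,s)\mapsto Z(s)$ is definable for $s$ in any compact rectangle in $\{\operatorname{Re}s>0\}$, subject to $|\operatorname{Im}s\cdot\log\ell_i|\le C$ for all $i$. Here $C$ is arbitrary.*
2. *For closed surfaces, $\det\Delta$ and every $\lambda_k$ are definable.*
3. *For closed surfaces, the eigenfunctions belonging to $\lambda_0,\dots,\lambda_k$ lie in a definable family.*

The restriction in part 1 cannot be dropped, because zeros accumulate on every segment of the critical axis when a closed surface degenerates.

**Corollary.** *For each $g\ge2$ and $k$ there are constants $C(g,k)$ and $N(g)$ such that the following holds.*

1. *Let $u$ be a real linear combination of eigenfunctions for $\lambda_0,\dots,\lambda_k$ on any closed hyperbolic surface of genus $g$. Then $u$ has at most $C(g,k)$ nodal domains, and its critical set has at most $C(g,k)$ components.*
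2. *For every $t$, the subsets $\{\lambda_k=\lambda_{k+1}\}$, $\{\lambda_k=t\}$ and $\{\lambda_k>t\}$ of $\mathcal M_g$ have at most $C(g,k)$ components.*
3. *The functions $\lambda_k$ and $\det\Delta$ take only finitely many values at their local extrema on $\mathcal M_g$.*
4. *Two surfaces in $\mathcal M_g$ whose Zeta functions agree at $N(g)$ points of $[2,3]$ are isospectral.*

Part 1 fails for general smooth metrics, even on a single surface [BLS]. Part 4 may be compared with the finiteness theorem of Buser and Courtois [BC], whose constant depends on the injectivity radius. Our constants are not effective.

Formula (0.1) comes from a transfer operator whose determinant is exactly Schulze's quotient. It deforms Mayer's operator for continued fractions [Ma]. Its matrix entries are Laplace integrals for which the real $\ell$-axis is a Stokes direction. The o-minimality theorem of van den Dries and Speissegger [DS], which concerns series summable in the positive direction, therefore does not apply.

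We sum in the imaginary direction instead. This gives a quasianalytic algebra of complex-valued functions, and real quantities are recovered only with the help of the $q_i$. The algebra is modelled on Tougeron's [To]. Section 4 adapts Zariski's local uniformisation [Za], in the spirit of [RSW], and Wilkie's idea of controlling exponentials by counting valuations [W1].

Section 1 constructs the transfer operator, and section 2 introduces the summable functions. Section 3 proves (0.1), section 4 constructs $\mathcal R$, and section 5 contains the applications. Quasianalyticity is proved in the appendix.

## 1 Surface geometry

### 1.1 Flags

Write $X=\Gamma\backslash\mathbb H$ and orient each $c_i$. The forward endpoints of the lifts of these curves are called *vertices*. The interior of each pair of pants is a union of two ideal triangles, whose corners spiral towards the three boundary curves in the chosen directions. The shears between the triangles are linear forms in the three lengths [Th, §3.9]. We lift these triangles to $\mathbb H$.

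Move a vertex to $\infty$. The lift of $c_i$ that ends there is the vertical line over a point $a_*$. The triangles with vertex $\infty$ have bases that tile one half-line bounded by $a_*$ if $c_i$ bounds a funnel, and both half-lines otherwise. On each such half-line the stabiliser of $\infty$ has two orbits of triangles. Their finite vertices are the *neighbours* of $\infty$, and $a^-<a<a^+$ denote consecutive neighbours.

**1.1 Definition.** A *flag* $\sigma=(p,p',p'')$ is an ordered triple of the vertices of a triangle. Its coordinate $z$ is the Möbius coordinate on $\partial\mathbb H$, of either orientation, in which $\sigma=(0,\infty,1)$. In this coordinate put
$$0^-=-\kappa_\sigma,\qquad I_\sigma^-=(-\kappa_\sigma,0),\qquad I_\sigma^+=(1,\infty).$$
The *successors* of $\sigma$ are the flags $(\infty,a,a^+)$ with $a\ge1$. A geodesic *passes* $\sigma$ if it runs from $I^-_\sigma$ to $I^+_\sigma$.

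Thus a geodesic passes $\sigma$ if it turns around $p$, crosses the edge $pp'$ into the triangle, and then turns around $p'$. The group $\Gamma$ acts freely on flags, with finitely many orbits.

For a successor $\sigma'=(\infty,a,a^+)$ we have $I^+_{\sigma'}=(a,a^+)$ and $I^-_{\sigma'}=(-\infty,a^-)$. In terms of $u=1/z$, the change from the coordinate of $\sigma'$ to that of $\sigma$ is
$$h(u)=\frac1{a+(a^+-a)u}.\tag{1.1}$$
Let $D_\sigma$ be the disc in the $u$-plane with diameter $(-1/(2\kappa_\sigma),3)$. On $\bar D_{\sigma'}$ the denominator in (1.1) has real part at least $(a+a^-)/2\ge1/2$. So $h$ maps $\bar D_{\sigma'}$ into the closed disc with diameter $[0,2]$, a compact subset of $D_\sigma$. In particular the maps $h$ contract the Poincaré metrics uniformly.

**1.2 Lemma.** *Let $\gamma\in\Gamma$ be hyperbolic, with an axis that does not cover any $c_i$. The flags passed by the axis form a single bi-infinite chain of successors. Conversely, if $\sigma_0,\dots,\sigma_n=\gamma\sigma_0$ is a chain of successors with $n\ge1$, then $\gamma$ is such an element and its axis passes all $\sigma_j$.*

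*Proof.* By discreteness, the endpoints $\xi_\pm$ of the axis are not endpoints of lifts of the $c_i$. So the axis crosses two sides of some triangle. Put their common vertex at $\infty$, with $\xi_-<\xi_+$. The limit point $\xi_+$ lies in a base $(a,a^+)$, and $\xi_-<a^-$. Hence the axis passes $(\infty,a,a^+)$.

If it passes $\sigma$, it passes exactly one successor $\sigma'$, the one whose base contains $\xi_+$. Between the edges of $\sigma$ and $\sigma'$ it turns around the same vertex throughout, so it passes no other flag there. By contraction, the arcs $I^+$ along the resulting chain shrink to $\xi_+$. The chain therefore contains every flag passed later. Invariance under $\gamma$ makes it bi-infinite.

For the converse, extend the chain periodically. The formulas above give $\bar I^+_{\sigma_{j+2}}\subset I^+_{\sigma_j}$ and $\bar I^-_{\sigma_j}\subset I^-_{\sigma_{j+2}}$. So $\gamma$ is hyperbolic, with its attracting point in all $I^+_{\sigma_j}$ and its repelling point in all $I^-_{\sigma_j}$. Its axis crosses an edge, so it covers no $c_i$. ∎

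### 1.2 A transfer operator

Take the direct sum of the Hardy spaces $H^2(D_\sigma)$, one for each orbit of flags, and put
$$(\mathcal L_sf)_{\sigma'}(u)=\sum(-h'(u))^s\,f_\sigma(h(u)).$$
The sum runs over the orbits of pairs consisting of a flag $\sigma$ and a successor in the orbit of $\sigma'$. The weights form finitely many sequences, each decreasing geometrically if $\operatorname{Re}s>0$. Hence $\mathcal L_s$ is a holomorphic family of trace class operators there.

**1.3 Proposition.** *For $\operatorname{Re}s>0$ we have $\det(1-\mathcal L_s)=Z(s)/\prod_{i=1}^dZ_{c_i}(s)$.*

*Proof.* By the fixed point formula for composition operators [Ru], each orbit of chains $\sigma_0,\dots,\sigma_n=\gamma\sigma_0$ contributes $e^{-s\ell(\gamma)}/(1-e^{-\ell(\gamma)})$ to $\operatorname{tr}\mathcal L_s^n$. Suppose a primitive element $\gamma_0$ shifts its chain by $n_0$. By lemma 1.2, the conjugacy class of $\gamma_0^m$ occurs $n_0$ times, with $n=mn_0$. For $\operatorname{Re}s>1$ this gives
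$$\sum_n\frac1n\operatorname{tr}\mathcal L_s^n=\sum_{[\gamma_0]}\sum_m\frac1m\,\frac{e^{-sm\ell(\gamma_0)}}{1-e^{-m\ell(\gamma_0)}},$$
where the classes of the $c_i^{\pm1}$ are omitted. Exponentiate and continue analytically. ∎

The traces do not change if the discs are moved slightly. Near a point $P\in\bar\Pi_L$ we therefore use the discs belonging to $P$.

### 1.3 Dependence on lengths and twists

Fix a flag $\sigma$, and let $\ell$ be the length of the curve whose lift ends at $\infty$. The stabiliser of $\infty$ is generated by $z\mapsto e^{\epsilon\ell}z+b$, with $\epsilon=\pm1$ and $b=1^+$. Put
$$\Lambda=\frac{e^{\epsilon\ell}-1}{\epsilon\ell b},\qquad y=\frac1{\epsilon\ell}\log(1+\epsilon\ell\Lambda z).\tag{1.2}$$
In the coordinate $y$ the generator is $y\mapsto y+1$. The successors on the same side of $a_*$ as $\sigma$ form two *near families*
$$h_n(u)=\Lambda\frac{\epsilon\ell}{e^{\epsilon\ell(y(u)+n)}-1},\qquad n\ge0.\tag{1.3}$$
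If $\epsilon=-1$ and the curve does not bound a funnel, there are also successors beyond $a_*=1/(\ell\Lambda)$. Writing $z=a_*(1+e^{-\ell y})$ there, we get two *far families*
$$h_n(u)=\Lambda\frac{\ell}{1+e^{-\ell(y(u)+n)}},\qquad n\in\mathbb Z.\tag{1.4}$$
Each family has its own function $y(u)$.

**1.4 Lemma.** *Let $P\in\bar\Pi_L$. The number $\Lambda$ and the neighbours on the near side are analytic in the lengths and twists near $P$. If $\ell\neq0$ at $P$, so are the neighbours on the far side. If $\ell=0$ at $P$, each $y(u)$ is holomorphic near $\bar D_{\sigma'}\times\{P\}$, and at $P$ its derivative $y'$ is a non-zero real constant.*

*Proof.* The shears are linear in the lengths. So the vertices and the holonomy of one pair of pants are analytic in the coordinate of any of its flags. Together with (1.2), this settles the near families.

On the far side, let $\hat y$ be the coordinate (1.2) of a flag of the adjacent pair of pants with the same vertex $\infty$. Then $y=\pm\hat y+\delta$, and it remains to show that $\delta$ is analytic.

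The twist $\tau\ell$ is the signed distance between the feet of two seams, one on each side. A seam lifts to the perpendicular from the vertical line to a geodesic with endpoints $z_1,z_2$. Here $z_1$ is a neighbour of $\infty$, and $z_2$ is the second fixed point of its stabiliser. In a coordinate $1/z$ centred at $z_1$, that fixed point is $(1-e^{\pm\ell'})/b'$, so $z_2$ is analytic even at $\ell'=0$. The foot of the seam has height $|z_1-a_*|^{1/2}|z_2-a_*|^{1/2}$. This corresponds to the analytic value $\frac12(y(z_1)+y(z_2))$, and likewise for $\hat y$. Hence $\delta$ is $\pm\tau$ plus an analytic function of the lengths. ∎

## 2 Summable functions

### 2.1 Definition and fundamental properties

We use *sectorial* variables $x\in\mathbb C^m$ and *ordinary* variables $y\in\mathbb C^n$. Let $K\subset\mathbb N_0^m\setminus\{0\}$ be finite, $0<\rho<1/4$, and $\Sigma_\rho=\{t\ne0:-\rho<\arg t<\pi+\rho\}$. For $p\ge1$ put
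$$\Omega_p=\bigl\{|x_i|<\rho,\ |y_j|<\rho:\ \text{for each }k\in K,\ x^k\in\Sigma_\rho\text{ or }|x^k|<\rho/p\bigr\}.$$

**2.1 Definition.** $\mathcal B(K,\rho)$ consists of the functions $f=\sum_pf_p$ on $\bigcap_p\Omega_p$ with $f_p$ holomorphic on $\Omega_p$ and
$$\sum_pe^{\rho(p-1)}\sup_{\Omega_p}|f_p|<\infty.$$
Such functions are *summable*, and $\|f\|$ is the infimum of these sums. We write $\mathcal A_{m,n}$ for the union over all $K$ and $\rho$, identifying functions that agree on a polysector $\{0<|x_i|<\epsilon,\ |\arg x_i|<\epsilon,\ |y_j|<\epsilon\}$.

The $\Omega_p$ decrease, so $\mathcal B(K,\rho)$ is a Banach algebra. Decreasing $\rho$ does not increase norms. We also allow values in a Banach space, in particular bounded holomorphic dependence on further parameters.

The set $\Omega_p$ contains the polydisc of radius $\rho/p$. So $f_p(w)$ differs from its Taylor polynomial of degree $N-1$ by at most $C_Np^N|w|^N\sup|f_p|$ on $\Omega_p$. Thus $f$ has an asymptotic expansion $\hat f=\sum\hat f_p\in\mathbb C[[x,y]]$. Being an asymptotic expansion, it is compatible with the operations below.

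**2.2 Lemma.**

1. *If $f(0)=0$, then $\|f\|\to0$ as $\rho\to0$.*
2. *Germs vanishing at $0$ may be substituted for ordinary variables. One may differentiate in these variables, and the implicit function theorem holds in them.*
3. *One may substitute $x_i=x'^{\alpha_i}(c_i+y_i')$, with $\alpha_i\in\mathbb N_0^{m'}\setminus\{0\}$ and $c_i>0$. In particular $\mathcal A_{m,n}$ is closed under $x_i\partial_{x_i}$.*
4. *One may recentre at any point of the polydisc with all $x_i\ge0$. The variables with $x_i>0$ become ordinary, and norms do not increase.*
5. *If $\hat f=0$, then $f=0$ in $\mathcal A_{m,n}$.*
6. *If $x_i$ divides $\hat f$, then $f/x_i\in\mathcal A_{m,n}$.*

*Proof.* For 1, replace $f_p$ by $f_p-f_p(0)$ and use dominated convergence.

For 2, write $f=\sum f_\beta(x)y^\beta$ with $\|f_\beta\|\le\|f\|\rho^{-|\beta|}$. By 1, substitution and the contraction argument for implicit functions can be carried out in a Banach algebra with smaller $\rho$.

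In 3, $x^k$ becomes a monomial $x'^{k'}$ times a function close to a positive constant. Let $K'$ be the set of these $k'$. For small $\rho'$ the substitution maps the new $\Omega_p$ into the old one, for all $p$. The same argument proves 4, where $k'=0$ imposes no condition.

Part 5 is proved in the appendix.

For 6, setting $x_i=0$ maps $\Omega_p$ into itself, and $f|_{x_i=0}=0$ by 5. In any point of $\Omega_p$ we may replace $x_i$ by an arbitrary number of modulus less than $\rho/p$. The Schwarz lemma then bounds $(f_p-f_p|_{x_i=0})/x_i$ by $2p\rho^{-1}\sup|f_p|$. ∎

### 2.2 Laplace integrals

Put
$$\Sigma=\{-\tfrac\pi4<\arg t<\tfrac{5\pi}4\},\quad V=\{-\tfrac{7\pi}8\le\arg\zeta\le-\tfrac\pi8\},\quad W_r=\{|t|\le r\}\cup\{|\arg t|\le\tfrac{3\pi}8\}.$$

**2.3 Lemma.** *Let $\phi(\ell,\zeta)$ be holomorphic near the set $\{|\ell|<r,\ \zeta\in V,\ \ell\zeta\in W_r\}$, and bounded on it by $M|\zeta|^{-3/4}e^{-|\zeta|}$. Integrate along $\arg\zeta=-\pi/4$.*

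1. *The function $\int\phi(\ell,\zeta)\,d\zeta$ of $\ell>0$ is summable, with $K=\{1\}$.*
2. *For bounded $s$, the function $\int(1\pm\frac i2x\zeta)^{s-1}\phi(x\theta,\zeta)\,d\zeta$ of $x,\theta>0$ is summable, with $K$ given by the monomials $x$ and $x\theta$.*

*The norms are at most $CM$, with $C$ and $\rho$ independent of $\phi$. Holomorphic parameters are allowed.*

*Proof.* We use the following *gluing at radius $R$*. Let $f,g$ be holomorphic, with $|f-g|\le\delta$ on $\Sigma\cap\{R/2<|t|<R\}$. Take a cut-off $\chi$ supported in $|t|<R$, equal to $1$ near $|t|\le R/2$, with $|\nabla\chi|\le C/R$. Then
$$\chi g+(1-\chi)f-\frac1{\pi t}*\bigl(1_\Sigma\,(g-f)\,\bar\partial\chi\bigr)$$
is holomorphic on $\Sigma\cup\{|t|<R/2\}$, wherever its first two terms are defined. The last term is $O(\delta)$. Holomorphic dependence on parameters is preserved.

1. Fix a direction in $V$. For $\ell\in\Sigma$, let $I(\ell)$ be the integral over the following path. Follow that direction up to radius $r/|\ell|$, then a circular arc in $V$, then the ray $\arg\zeta=-\pi/4-\frac12\arg\ell$. Along this path $\ell\zeta\in W_r$. So $I$ is holomorphic, and it extends the given integral.

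The integral $I_p$ over the straight segment of length $p$ in the fixed direction is holomorphic for $|\ell|<r/p$. Where both are defined, $I-I_p=O(Me^{-p/2})$. Gluing at radius $r/p$ gives a function $F_p$ on $\Omega_p$, and $F_{p+1}-F_p=O(Me^{-p/2})$ on $\Omega_{p+1}$. Hence $I=F_1+\sum(F_{p+1}-F_p)$ is summable.

2. Choose the direction $-7\pi/8$ for the upper sign and $-\pi/8$ for the lower sign. For $x\in\Sigma$ this direction makes an angle of at least $\pi/8$ with the branch point $\pm2i/x$. If $|\ell|<r|x|/4$, then $|x\zeta|>4$ on the rest of the path. So the same path defines a bounded holomorphic function $I(x,\ell)$ for $x,\ell\in\Sigma$ with $|x|<8$ and $|\ell|<\min(r,r|x|/4)$. For positive $x,\ell$ the path can be straightened without meeting the branch point. The function $I_p(x,\ell)$ is holomorphic if $|\ell|<r/p$ and either $x\in\Sigma$ or $|x|<1/p$.

First fix $x\in\Sigma$ with $|x|>4/p$, and glue $I$ to $I_p$ in the variable $\ell$ at radius $r/p$. Call the result $F_p'(x,\ell)$. Next fix $|\theta|<r/16$, and glue $F'_p(x,x\theta)$ to $I_p(x,x\theta)$ in the variable $x$ at radius $8/p$. The result $F_p$ is holomorphic on $\Omega_p$. It is within $O(Me^{-p/2})$ of $I$ and of $I_p$ wherever these are defined. At each point of $\Omega_{p+1}$, either $I$ is defined or both $I_p$ and $I_{p+1}$ are. We conclude as before. ∎

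## 3 The Zeta function of a degenerating surface

### 3.1 Auxiliary sums

Let $j\ge0$, let $(\alpha,\beta)$ be $(s+j,s)$ or $(s,s+j)$, and put
$$\nu=\alpha+\beta,\qquad \Psi^\pm(y)=\ell^\nu e^{-\alpha\ell y}(1\pm e^{-\ell y})^{-\nu},\qquad q=e^{-2\pi^2/\ell}.$$
For the families (1.3) and (1.4), respectively,
$$(-h_n')^sh_n^j=\Lambda^{s+j}(y')^s\,\Psi^-(y+n),\qquad(-h_n')^sh_n^j=\Lambda^{s+j}(-y')^s\,\Psi^+(y+n).\tag{3.1}$$

**3.1 Lemma.** *Let $s$ and $y$ range over bounded open sets, and let $\eta>0$. There are $N,\rho,C$, independent of $j$, such that each of the sums*
$$\sum_{n\in\mathbb Z}\Psi^+(y+n),\qquad\sum_{n\ge N}\Psi^-(y+n)$$
*equals, for $\operatorname{Re}s>0$ and small $\ell>0$,*
$$A_j(\ell,q;s,y)+\frac{a_j(\ell;s)+\ell^{2s-1}b_j(\ell;s)}{\sin2\pi s}.$$
*Here $A_j\in\mathcal B(\{1\},\rho)$, with $\ell$ sectorial and $q$ ordinary. The functions $a_j,b_j$ are holomorphic, real for real arguments, and independent of $y$. All three have norm at most $C\eta^j$.*

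*Proof.* **The two-sided sum.** By Poisson summation it is $\sum_mT_me^{2\pi imy}$, where Euler's integral gives
$$T_m=\ell^{\nu-1}\frac{\Gamma(\alpha+2\pi im/\ell)\,\Gamma(\beta-2\pi im/\ell)}{\Gamma(\nu)}.$$
The term $T_0$ gives $b_j=\ell^j\sin(2\pi s)\,\mathrm B(s,s+j)$. It has the required bound, since $\sin(\pi s)\mathrm B(s,s+j)$ is entire and grows polynomially in $j$.

Put $\mu=2\pi i/\ell$ and $R(\ell)=\mu^{1-2s}\Gamma(s+\mu)/\Gamma(1-s+\mu)$. For $m\ne0$ the reflection formula yields
$$T_m=\frac{(2\pi)^{2s}|m|^{2s-1}}{\Gamma(2s+j)}\;\frac{q^{|m|}R(\ell/|m|)}{1-e^{-2\pi is}q^{2|m|}}\;\prod_{r=0}^{j-1}\bigl(\ell(s+r)\pm2\pi im\bigr).$$
Gauss's integral for $\Gamma'/\Gamma$ gives
$$\log R(\ell)=\int_0^{e^{-i\pi/4}\infty}e^{-2\pi i\zeta}\Bigl(2s-1-\frac{\sinh((s-\frac12)\ell\zeta)}{\sinh(\ell\zeta/2)}\Bigr)\frac{d\zeta}\zeta.$$
So $R$ is summable by lemma 2.3. The substitution $\ell\mapsto\ell/|m|$ preserves each $\Omega_p$ and does not increase the norm.

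We have $|\Gamma(2s+j)|^{-1}\le C2^j/j!$. If $C\rho\le\eta/2$, the factors of $T_m$ that depend on $j$ therefore have norm at most
$$C\prod_{r<j}\Bigl(C\rho+\frac{4\pi|m|}{r+1}\Bigr)\le C\eta^je^{8\pi|m|/\eta}.$$
Hence $\|T_m\|\le C\eta^j(C'\rho)^{|m|}$ with $C'$ independent of $\rho$. The series over $m\ne0$ converges in $\mathcal B$ for small $\rho$.

**The one-sided sum.** Put $w=y+N-\frac12$. The Abel–Plana formula expresses the sum as
$$\int_w^\infty\Psi^--\int_0^{e^{i\pi/4}\infty}\frac{\Psi^-(w+\zeta)}{1+e^{-2\pi i\zeta}}d\zeta-\int_0^{e^{-i\pi/4}\infty}\frac{\Psi^-(w+\zeta)}{1+e^{2\pi i\zeta}}d\zeta.$$
We replace the direction $\pi/4$ by $3\pi/4$. The new ray passes between the branch points $0$ and $2\pi i/\ell$ of $\Psi^-$. Since $\operatorname{Re}\alpha,\operatorname{Re}\beta>0$, the difference of the two integrals is the integral over the line $w+\zeta=t+i\pi/\ell$, $t\in\mathbb R$. On that line
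$$\Psi^-=e^{-i\pi\alpha}\Psi^+(t),\qquad\frac1{1+e^{-2\pi i\zeta}}=-\sum_{m\ge1}q^me^{2\pi im(t-y)}.$$
The sum is therefore
$$\int_w^\infty\Psi^-+\int_0^{e^{-i\pi/4}\infty}\frac{\Psi^-(w-\zeta)-\Psi^-(w+\zeta)}{1+e^{2\pi i\zeta}}d\zeta+e^{-i\pi\alpha}\sum_{m\ge1}q^mT_{-m}e^{-2\pi imy}.\tag{3.2}$$
The last term has been estimated already.

For the other two, write
$$\Psi^-(t)=t^{-\nu}g(\ell t),\qquad g(v)=\Bigl(\frac{v/2}{\sinh(v/2)}\Bigr)^{2s}\Bigl(\frac{\pm v}{e^{\pm v}-1}\Bigr)^j.$$
Within distance $1$ of $\pm W_1$, the function $g$ is holomorphic and bounded by $Ce^{C|v|}(C(1+|v|))^j$. For large $N$ and $\zeta\in V$, the points $w\pm\zeta$ have distance at least $N/4$ from $(-\infty,0]$. Choose $N$ large and then $r$ small, so that $C(r+4/N)\le\eta$. Since $|1+e^{2\pi i\zeta}|^{-1}\le Ce^{-2|\zeta|}$ on $V$, lemma 2.3 applies to the middle term of (3.2) with $M=C\eta^j$.

Finally, $\int_w^N\Psi^-$ is holomorphic at $\ell=0$ and is $O(\eta^j)$. With $g=\sum g_rv^r$,
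$$\int_N^\infty\Psi^-=\ell^{\nu-1}\frac{\sin\pi\beta}{\sin\pi\nu}\,\mathrm B(\alpha,\beta)+\sum_{r\ge0}g_r\ell^r\frac{N^{1+r-\nu}}{\nu-r-1}.$$
For $\operatorname{Re}\nu<1$ this is $\int_0^\infty-\int_0^N$, and it extends by continuation in $\nu$. The two terms define $b_j$ and $a_j$. They have the required bounds, because $|g_r|\le C2^j$ and $\sin(2\pi s)/(\nu-r-1)$ is bounded. ∎

### 3.2 Geometrically finite surfaces

**3.2 Theorem.** *Let $P\in\bar\Pi_L$, and let $U$ be a disc with real centre and closure in $\{\operatorname{Re}s>0\}$. Then (0.1) holds near $P$ for $s\in U$, with $F_\nu\in\mathcal B(K,\rho)$ depending holomorphically on $s$. The sectorial variables are the $\ell_i$, $i\in I$, and $K$ consists of the unit vectors. The ordinary variables are the $q_i$ and the remaining coordinates, centred at $P$. On actual surfaces, each $F_\nu$ is real for real $s$.*

*Proof.* Let $e_k=e_1^k$ be the standard basis of $H^2(D_\sigma)$, where $e_1$ maps $D_\sigma$ affinely onto the unit disc. There are $\vartheta<1$ and $r_0>0$ such that $|e_1|\le\vartheta$ within distance $r_0$ of the disc with diameter $[0,2]$. We examine the contribution of each family to $\mathcal L_se_k$.

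Suppose first that its curve is not pinched at $P$. By lemma 1.4, the denominators in (1.1) are
$$a_*+e^{\pm n\ell}(z_0(u)-a_*),$$
with $a_*$ and the affine function $z_0$ analytic in the parameters. If $e^{\pm n\ell}$ is unbounded in the family, then $a_*<a^-$, so $z_0\neq a_*$ on $\bar D_{\sigma'}$. Thus the maps $h_n$ tend uniformly to $1/a_*$ or to $0$. Their weights decrease geometrically, uniformly for $s\in U$ and for complex parameters near $P$. The contribution is holomorphic and $O(\vartheta^k)$. The same is true of the first $N$ terms of a near family at a pinched curve.

For the remaining sums write $e_k=\sum f_ju^j$, with $|f_j|\le\vartheta^kr_0^{-j}$. Apply (3.1) and lemma 3.1, with $\eta|\Lambda|\le r_0/2$. The terms $A_j$ give a summable function of norm $O(\vartheta^k)$. The terms $a_j,b_j$ give multiples of the single function $(\pm y')^s$. Hence
$$\mathcal L_s=\mathcal L^0+\frac1{\sin2\pi s}\sum_{r=1}^M\bigl(\mathcal L_r+\ell_{i(r)}^{2s-1}\mathcal L_r'\bigr),$$
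where $\mathcal L_r$ and $\mathcal L_r'$ take values in the same line. In all these operators, the entries of the column belonging to $e_k$ are summable, with norm $O(\vartheta^k)$. They are real for real $s$.

For such a matrix $T$, the expansion of $\det(1-T)$ in principal minors converges in $\mathcal B$. Indeed, the minors of size $n$ have total norm at most $n!\,C^n\vartheta^{cn^2}$. Now
$$\det\Bigl(1-\mathcal L^0-\sum_r(t_r\mathcal L_r+t_r'\mathcal L_r')\Bigr)$$
is affine in each pair $(t_r,t_r')$. Its coefficients are integer combinations of its values at $t_r,t_r'\in\{0,1\}$. So they are summable, and real for real $s$. Proposition 1.3 completes the proof. ∎

## 4 An o-minimal structure

Let ${}^*\mathbb R$ be a sufficiently saturated elementary extension of $\mathbb R$, in the language of all real relations and functions, and let ${}^*\mathbb C={}^*\mathbb R(i)$. Let $v$ be the valuation whose ring consists of the finite elements, so that infinitesimals have positive value. We write $\operatorname{st}$ for the standard part.

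### 4.1 Counting valuations

A *point* for $\mathcal A_{m,n}$ is a tuple $(x,y)$ of infinitesimals in ${}^*\mathbb C$ such that each $x_i$ is non-zero and has infinitesimal argument. Germs can be evaluated at points. A point is *free* if the $v(x_i)$ are linearly independent over $\mathbb Q$.

A *chart* at a point $a$ is a composite $\pi$ of substitutions from parts 2 and 3 of lemma 2.2, together with a free point $a'$ such that $\pi(a')=a$. A germ is *normal* if it is zero or of the form $x^\alpha U$ with $U(0)\ne0$.

**4.1 Lemma.** *Given a point and finitely many germs, there is a chart in which they are all normal.*

*Proof.* We use Perron's lemma [El]: finitely many non-negative elements of a finitely generated ordered abelian group are non-negative integer combinations of some basis of positive elements.

Apply it to the $v(x_i)$, and choose monomials $x'_j$ in $x$ whose values form the basis. Then $x_i=x'^{\alpha_i}(c_i+y_i')$ with $c_i>0$ and $y_i'$ infinitesimal. So we may assume that the point is free.

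At a free point, the same step introduces no ordinary variables, even if we admit rational exponents. It turns any given non-negative elements of the $\mathbb Q$-span of the $v(x_i)$ into values of monomials. In particular it orders any finite set of monomials by divisibility.

We now argue by induction on $n$, for all $m$, using charts that do not increase $n$. These preserve normality, so it suffices to treat one germ $f$. If $n=0$ and $f\neq0$, the series $\hat f$ has finitely many minimal monomials. Order them by divisibility and divide by the least one, using lemma 2.2.

Let $n>0$, and expand $f=\sum_jf_jy_n^j$. Finitely many $\hat f_j$ generate the ideal of all of them. Make these normal by induction, and order their monomials. Either $f$ becomes zero, or after division by a monomial $f(0,\dots,0,y_n)$ vanishes to a finite order $r$.

We use a second induction, on $r$. If $r=0$, then $f$ is a unit. Otherwise solve $\partial_{y_n}^{r-1}f=0$ for $y_n$ and translate, so that $f_{r-1}=0$ and $f_r$ is a unit. Make $f_0,\dots,f_{r-2}$ normal. There are three cases for the value of $y_n$ at the point.

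- It is zero. Substitute $y_n=0$, which lowers $n$.
- Its valuation is independent of the $v(x_i)$. Substitute $y_n=e^{i\varphi}x_{m+1}$, with $\varphi=\operatorname{st}\arg y_n$. This also lowers $n$.
- Otherwise, after a Perron step, $y_n=x^\beta(c+y_n')$ with $c\in\mathbb C^\times$ and $y_n'$ infinitesimal.

In the last case, order the monomials of the non-zero terms $f_jx^{j\beta}$, $j\le r$, and divide $f$ by the least one. On the $y_n'$-axis the quotient is $Q(c+y_n')$. Here $Q\ne0$ is a polynomial of degree at most $r$ without a term of degree $r-1$. Since $c\ne0$, it vanishes at $c$ to order less than $r$. ∎

**4.2 Proposition.** *Suppose that $r$ germs in $\mathcal A_{m,n}$ vanish at a point $a$ and have independent differentials there. Then the valuations of the non-zero values $h(a)$, $h\in\mathcal A_{m,n}$, span a $\mathbb Q$-space of dimension at most $m+n-r$.*

*Proof.* Let $h_1(a),\dots,h_t(a)$ have independent valuations. Choose a chart $\pi$ in which the $h_i$ and the given $r$ germs are normal. The latter become identically zero, so $d\pi(a')$ has rank at most $m+n-r$.

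On the other hand, $h_i\circ\pi=x^{\alpha_i}U_i$ with linearly independent $\alpha_i$. At $a'$ we have $\operatorname{st}\bigl(x_j\partial_{x_j}\log(h_i\circ\pi)\bigr)=\alpha_{ij}$. So $d\pi(a')$ has rank at least $t$. ∎

### 4.2 Admissible functions

Call a function *elementary* if it is built from real constants and coordinates by field operations and $\exp$.

**4.3 Definition.** A function $G$ on an open set $Q\subset\mathbb R^n$ is *admissible* if every $a\in{}^*Q$ has a neighbourhood, possibly infinitesimal, on which
$$G=F_1(\phi)/F_2(\phi).$$
Here $\phi$ is a tuple of elementary functions such that $\phi(a)$ is a point, the $F_i$ are summable germs, and $F_2(\phi(a))\ne0$. Let $\mathcal R$ be the real ordered field expanded by all real-valued admissible functions on the spaces $\mathbb R^n$.

Admissible functions are analytic, since no sectorial variables occur at a standard point. At any $a$, an elementary function is a constant plus an infinitesimal, or the reciprocal of an infinitesimal. So elementary functions are admissible. By lemma 2.2, the admissible functions form a ring closed under differentiation.

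By recentring, an element of $\mathcal B(K,\rho)$ composed with an elementary map into $(0,r)^m\times(-r,r)^n$, $r<\rho$, is admissible. An open box is the image of $\mathbb R^n$ under an elementary diffeomorphism. Hence real-valued admissible functions on boxes are definable in $\mathcal R$, and $\mathcal R$ expands $\mathbb R_{\mathrm{an},\exp}$.

**4.4 Proposition.** *Let $G(u,b)$ be an $n$-tuple of terms of $\mathcal R$, with $u\in\mathbb R^n$. The number of non-degenerate zeros of $G(\cdot,b)$ is bounded independently of $b$.*

*Proof.* Otherwise saturation gives a small elementary substructure $k\prec{}^*\mathbb R$, a parameter $b$ in $k$, and a non-degenerate zero $a\notin k^n$.

**Presentations.** To a real variable $u$ with value $u_0$ attach the local coordinate $\tilde u=u-\operatorname{st}u_0$ if $u_0$ is finite, and $\tilde u=1/u$ otherwise. Regard $\tilde u$ as sectorial if its value is positive.

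A *presentation* of a tuple in ${}^*\mathbb R$ is a system of equations, as many as unknowns, which the tuple solves with non-zero Jacobian. Some number $e$ of the equations are of the form $u_i=\exp u_j$. The others are $F(\tilde u,\tilde b)=0$, with $F$ a summable germ and with parameters $b$ in $k$. The germs $F$ may be complex-valued. After clearing denominators, polynomial equations over $k$ are of this second type.

Introduce an unknown for every subterm of $G$. Replace each admissible function by its local form $F_1(\phi)/F_2(\phi)$, and introduce unknowns for the subterms of $\phi$ too. The added equations are triangular. We obtain a presentation of a real tuple that does not lie in $k$. Among all such tuples and presentations, choose one with minimal $e$, and call the tuple $a$ again.

Let $\xi^1,\dots,\xi^e$ be the exponents and $E^i=\exp\xi^i$. We claim:

$(*)$ *No non-trivial rational combination of the $\xi^i$ is at finite distance from $k$.*

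Suppose $\sum m_i\xi^i=c+\eta$, with integers $m_i$, $m_e\ne0$, $c\in k$ and $\eta$ infinitesimal. Add this equation and the unknown $\eta$. Replace $E^e=\exp\xi^e$ by $\prod(E^i)^{m_i}=e^c\exp\eta$. Logarithmic differentiation shows that the Jacobian stays non-zero. But $\exp\eta$ is a holomorphic germ, so $e$ has dropped. This proves $(*)$. Equivalently, the $v(E^i)$ are independent modulo $v(k^\times)$.

**Independent copies.** Take a coheir sequence $a_1,a_2,\dots$ of the type of $a$ over $k$ [TZ, §8.1]. It is indiscernible over $k$. Moreover, any formula over $k,a_1,\dots,a_{j-1}$ that holds for $a_j$ also holds for some tuple in $k$. For $u\in k[a]$, let $u_j$ be its value at $a_j$.

If some elements of $k[a]$ have independent valuations modulo $v(k^\times)$, then so do all their copies together. Indeed, a relation says that a product of powers of these copies, times an element of $k$, has modulus between two positive real numbers. Replace the last $a_j$ involved by a tuple in $k$. By induction, no earlier copy is involved. The relation then concerns $a_j$ alone, and so it is trivial.

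It follows that *$v(k(a)^\times)/v(k^\times)$ has rational rank at most $e$, for any tuple with a presentation containing $e$ exponentials.* Suppose $e+1$ elements of $k[a]$ had independent values. Let $r$ be the number of parameters, including their coefficients, and take $N>r$ copies. By proposition 4.2, their values span a space of dimension at most $Ne+r$. But $N(e+1)$ of these values are independent.

**The contradiction.** The pair $(a_1,a_2)$ has a presentation with $2e$ exponentials, whose values are independent modulo $v(k^\times)$. So these values span the quotient over $\mathbb Q$.

Let $\Xi$ be the $\mathbb Q$-span of the $\xi^i$, and let $u\in k[a]\setminus k$. Then $u_1\ne u_2$. Hence there are $\eta,\eta'\in\Xi$ and $c\in k$ with
$$\log|u_i-u_j|=\eta_i+\eta'_j+c+O(1)\qquad(i<j),\tag{4.1}$$
first for $(i,j)=(1,2)$ and then for all pairs by indiscernibility.

We cannot have $\eta=\eta'=0$. In that case, replacing $a_2$ by a tuple in $k$ gives $u_0\in k$ such that $e^{-c}(u_1-u_0)$ is finite. The number $e^{-c}(u_2-u_0)$ has the same standard part. So $e^{-c}(u_1-u_2)$ is infinitesimal, contrary to (4.1). In particular $e>0$.

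For $u\in\Xi\setminus\{0\}$, the differences $u_i-u_j$ are infinite, by $(*)$ and the coheir property. Since $\Xi$ has finite dimension, $v(u_2-u_3)$ takes finitely many values. Choose $u$ for which it is largest. The sequence $(u_i)$ is monotone, so (4.1) gives
$$|\eta_2-\eta_3|=\log\frac{|u_2-u_4|}{|u_3-u_4|}+O(1),\qquad|\eta'_2-\eta'_3|=\log\frac{|u_1-u_3|}{|u_1-u_2|}+O(1).$$
Both are at most $\log(1+|u_2-u_3|)+O(1)$, which is infinitely small compared with $|u_2-u_3|$. One of $\eta,\eta'$ is non-zero, so this contradicts the choice of $u$. ∎

**4.5 Theorem.** *The structure $\mathcal R$ is o-minimal.*

*Proof.* We use Wilkie's theorem of the complement [W2]: an expansion of the real ordered field by total $C^\infty$ functions is o-minimal if the sets in each quantifier-free definable family have a bounded number of components. Such sets are projections of zero sets of terms. So it suffices to consider $\{G(\cdot,b)=0\}$ for a single term $G$.

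Suppose that $N$ components meet the open ball of radius $R$. Cover the zeros in the closed ball by $N$ disjoint bounded open sets, each containing a zero in the open ball. Put $H=G^2+\epsilon(|u|^2-R^2)$. For small $\epsilon>0$ these sets cover $\{H\le0\}$. So $H$ is negative somewhere in each of them, and positive on its boundary.

For a small regular value $w$ of $\nabla H$, the function $H-\langle w,u\rangle$ therefore has $N$ non-degenerate critical points. The components of $\nabla H$ are terms, so proposition 4.4 bounds $N$. ∎

## 5 Applications

From now on, definable means definable in $\mathcal R$. Since $\bar\Pi_L$ is compact, we may work near one of its points.

### 5.1 The Zeta function and the eigenvalues

**5.1 Theorem.** *Let $S$ be a compact rectangle in $\{\operatorname{Re}s>0\}$, and let $C>0$. Then $Z(s)$ is definable on*
$$\{(\ell,\tau,s)\in\Pi_L\times S:\ |\operatorname{Im}s\cdot\log\ell_i|\le C\text{ for all }i\}.$$

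*Proof.* After the substitution $q_i=e^{-2\pi^2/\ell_i}$, the functions $F_\nu$ are admissible. They are real for real $s$, so $\overline{F_\nu(s)}=F_\nu(\bar s)$ is admissible too. Their real and imaginary parts are therefore definable. On the given set, $\ell_i^{2s-1}$ is definable by $\exp$ and restricted trigonometric functions. So the quotient (0.1) is definable. Points with $2s\in\mathbb Z$ are included by taking limits.

It remains to treat $Z_c(y)$ for small $\ell=\ell(c)$ and $y\in S$. Apply lemma 3.1 with $j=0$ and $s$ in a neighbourhood of $[0,1/4]$. By the same reflection argument in $y$, the function $G=\sum_{n\ge N}\Psi^-(y+n)$ is definable for $0<s<1/4$. So is
$$\lim_{s\downarrow0}\frac1s\Bigl(\frac{e^{-s\ell(y+N)}}{1-e^{-s\ell}}-\ell^{-2s}G\Bigr)=2\sum_{n\ge N}\log\bigl(1-e^{-\ell(y+n)}\bigr).$$
Its imaginary part is $O(|\operatorname{Im}y\cdot\log\ell|)$, which is bounded. Its exponential is thus definable, and so are the first $N$ factors of $Z_c$. ∎

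**5.2 Remark.** Limits of definable functions are definable. By the continuity theorem of [Sc], theorem 5.1 therefore also holds for surfaces with cusps, for real $s$ in bounded intervals in $(1/2,\infty)$.

For the rest of the paper the surfaces are closed. The coordinate (1.2), written $y=\xi+iY$, identifies a collar of a geodesic of length $\ell<1$ with
$$\xi\in\mathbb R/\mathbb Z,\qquad1\le Y\le\pi/\ell-1,\qquad ds^2=\frac{\ell^2}{\sin^2\ell Y}\,(d\xi^2+dY^2).$$

**5.3 Theorem.** *The functions $\lambda_k$ and $\det\Delta$ are definable on $\Pi_L$.*

*Proof.* The determinant is a constant multiple of $Z'(1)$ [Sa].

The conformal factor on the collar is at least $Y^{-2}$. Test functions $Y^{1/2}f(\log Y)$ supported in $1\le Y\le1/\ell$ therefore give
$$\lambda_k\le\frac14+\frac{\pi^2(k+1)^2}{\log^2\ell}.\tag{5.1}$$
Write $\lambda_j=s_j(1-s_j)$ with $s_j\in[\frac12,1]\cup(\frac12+i\mathbb R_+)$. By (5.1), the numbers $s_0,\dots,s_k$ lie in a region covered by theorem 5.1.

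By Selberg's theorem, the $s_j$ are exactly the zeros of $Z$ on these two segments. The order of a zero is the multiplicity of the eigenvalue, or twice that at $s=1/2$. Derivatives of $Z$ can be taken in the real direction and are definable. This gives a first-order definition of $\lambda_k$. ∎

### 5.2 Eigenfunctions

**5.4 Theorem.** *Let $k\ge0$ and $P\in\bar\Pi_L$. Near $P$, the surfaces are covered by finitely many disc and collar charts with the following property. In each chart, all real eigenfunctions for $\lambda_0,\dots,\lambda_k$, on all these surfaces, belong to one definable family of functions.*

*Proof.* Let $s$ range over a small neighbourhood of a compact part of the two segments that contains $s_0,\dots,s_k$.

**The collars.** Put $\theta=\ell Y$ and $x=1/Y$. For $m\ge1$ and $\mu=2\pi im/\ell$ let
$$J_m(\theta)=\mu^s\int_0^{e^{-i\pi/4}\infty}e^{-\mu v}\Bigl(\frac{2\sinh(v/2)\sinh(i\theta-v/2)}{\sinh i\theta}\Bigr)^{s-1}dv.$$
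Up to a constant, $e^{-2\pi mY}J_m(\theta)$ is the integral of $e^{-\mu t}$ against
$$\bigl(\sin\theta/(\cosh t-\cos\theta)\bigr)^{1-s},\qquad t=v-i\theta.$$
This is a power of the Poisson kernel. So $e^{-2\pi mY}J_m(\theta)$ solves the equation for the Fourier modes $\pm m$ of an eigenfunction. The boundary terms at $v=0$ vanish for large $\operatorname{Re}s$, and the equation extends by continuation. Since $J_m(\pi-\theta)=J_m(-\theta)$, the even and odd solutions are
$$\phi_m^\pm(Y)=e^{-2\pi mY}J_m(\theta)\pm e^{-2\pi m(\pi/\ell-Y)}J_m(-\theta).$$

By symmetry it suffices to consider $\theta\le\pi/2$. The substitution $v=\ell\zeta$ gives
$$J_1(\pm\theta)=(2\pi i)^s\int e^{-2\pi i\zeta}\zeta^{s-1}\bigl(1\pm\tfrac i2x\zeta\bigr)^{s-1}g(\ell\zeta,\pm\theta)\,d\zeta.$$
Here $g(v,\theta)$ is holomorphic and of exponential growth for $v\in W_1$ and $\theta$ near $[-\pi/2,\pi/2]$, with $g(0,\theta)=1$.

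For small $x$ and $\theta$, part 2 of lemma 2.3 shows that $J_1(\pm\theta)$ is summable in $(x,\theta)$, with value $\Gamma(s)$ at the origin. For $\theta$ bounded away from $0$, write $x=\ell/\theta$. Then part 1 shows that it is summable in $\ell$ and holomorphic in $\theta$. The function $J_m$ is obtained by dividing $x$ and $\ell$ by $m$, so these statements are uniform in $m$.

By parts 1 and 4 of lemma 2.2, we can fix $Y_0$ so large that $e^{2\pi mY_0}\phi_m^\pm(Y_0)$, as a summable function of $(\ell,q)$, is close to $\Gamma(s)$ for all $m$. The solutions of the Dirichlet problem on $[Y_0,\pi/\ell-Y_0]$ are then
$$\frac{\phi_m^\pm(Y)}{\phi_m^\pm(Y_0)}=e^{-2\pi m(Y-Y_0)}A^\pm_m+e^{-2\pi m(\pi/\ell-Y-Y_0)}B^\pm_m,\tag{5.2}$$
with summable $A^\pm_m,B^\pm_m$ of bounded norm.

Call $Y_0+1<Y<\pi/\ell-Y_0-1$ the *inner collar*. There the two exponentials in (5.2) are $m$-th powers of elementary functions bounded by $e^{-2\pi}$. We treat these as ordinary variables. A Fourier series formed from (5.2), with summable coefficients of bounded norm, then converges in $\mathcal B$ after recentring at the standard part of any point. It is therefore admissible on the inner collar, jointly with the parameters.

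**Reduction to finite dimension.** Cover the complement of the inner collars of the pinched curves by finitely many hyperbolic discs. Take them so small that their Dirichlet problems are uniquely solvable for all our $s$. By lemma 1.4 and (1.2), we can take fixed model discs whose transition maps, among themselves and to the collar coordinates, are analytic in the parameters near $P$.

Let $\gamma$ be the disjoint union of the boundary circles of the discs and the circles $Y=Y_0$ and $Y=\pi/\ell-Y_0$. Cut $\gamma$ into finitely many closed arcs, each contained in an open disc or in an inner collar. For $f\in L^2(\gamma)$, define $Tf$ on each arc by solving the Dirichlet problem with data $f$ in that disc or collar. In a collar, omit the constant Fourier mode.

The Poisson kernel of a disc is analytic in the interior point and in $s$. Together with (5.2), this shows that $T$ is an operator-valued summable function of $(\ell,\tau,q,s)$. Its values have bounded kernels, so they are compact. They are real on actual surfaces if $s(1-s)$ is real.

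If $u$ is an eigenfunction and $f=u|_\gamma$, then $f-Tf$ consists of the omitted constant modes. Near each end of a collar these are spanned by two solutions with fixed Cauchy data, which are analytic in $(\ell,s)$. So $f-Tf$ lies in the span of finitely many real vectors $\psi_j$ that are analytic in the parameters.

Fix a value $s_*$ on the segments. Choose a real operator $T_0$ of finite rank within distance $1/4$ of the value of $T$ at $(P,s_*)$, and add a basis of its range to the $\psi_j$. Near $(P,s_*)$ we have $\|T-T_0\|<1/2$ in $\mathcal B$. Hence $f$ lies in the span of the finitely many real summable vectors
$$f_j=(1-T+T_0)^{-1}\psi_j.$$
Solve the Dirichlet problems with data $f_j$. This gives real admissible functions on slightly smaller discs and, without the constant mode, on the inner collars. They are definable, since an inner collar is parametrised by a box through an elementary map. Thus $u$, apart from its constant modes on the collars, is a linear combination of finitely many definable functions.

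**The constant modes.** These solve $u''+s(1-s)u/\sin^2\theta=0$. On $(0,\pi/2]$ the solutions are spanned by $\theta^s$ and $\theta^{1-s}$ times analytic functions of $(s,\theta^2)$. At $s=1/2$ one takes a derivative in $s$. On the collar $\theta\ge\ell$, so these solutions are definable by (5.1). Finitely many choices of $s_*$ suffice, which completes the proof. ∎

### 5.3 Finiteness on moduli space

We prove the corollary of the introduction. The sets in a definable family have a bounded number of components [vdD, ch. 3], and finitely many boxes $\Pi_L$ cover $\mathcal M_g$. Part 2 follows at once from theorem 5.3.

For part 1, the linear combinations $u$ form a definable family in each chart of theorem 5.4. Apply the bound to $\{u>0\}$, $\{u<0\}$ and $\{du=0\}$, and add over the charts.

For part 3, the set of values of a function at its local extrema on a box is countable. Here it is also definable, hence finite.

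For part 4, the zero sets of $Z_X-Z_{X'}$ in $[2,3]$ form finitely many definable families. Those that are finite therefore have bounded cardinality. If one is infinite, then $Z_X=Z_{X'}$ by analyticity, and the surfaces are isospectral. ∎

## A Quasianalyticity

We prove part 5 of lemma 2.2. It is a form of the relative Watson lemma of Malgrange and Ramis [MR], for sectors that are nested but not symmetric.

Let $\hat f=0$. We may assume $K\neq\emptyset$. Fix $y$ and $x^0\in(0,\rho)^m$, and put
$$\phi_p(t)=f_p(tx^0,y),\qquad\Phi_p=\phi_1+\dots+\phi_p.$$
Let $\kappa_1<\dots<\kappa_r$ be the degrees $|k|$, $k\in K$, and let $\kappa_{r+1}=\infty$. Put $S_0=\mathbb C$ and $S_j=\{-\rho<\kappa_j\arg t<\pi+\rho\}$. These sets decrease. So $\phi_p$ is holomorphic and $O(e^{-\rho p})$ on $S_j\cap\{|t|<(\rho/p)^{1/\kappa_{j+1}}\}$. We prove by induction:

$(H_j)$ *On each closed subsector of $S_j$ there are $c,C>0$ such that $|\Phi_p(t)|\le Ce^{-cp}$ for $|t|\le c\,p^{-1/\kappa_{j+1}}$.*

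**The case $j=0$.** The Taylor coefficients of the $\phi_p$ add up to zero, since their sums are holomorphic in $y$ with vanishing Taylor series. Put $R_p=(\rho/p)^{1/\kappa_1}$. For $n\le\rho p/2$, Cauchy's estimate bounds the $n$-th coefficient of $\Phi_p$, multiplied by $R_p^n$, by
$$C\sum_{l>p}e^{-\rho l}(l/p)^n\le Ce^{-\rho p/2}.$$
For all $n$ this product is bounded by $C$. Summation on $|t|\le R_p/2$ gives $(H_0)$.

**The inductive step.** Use a variable $z=e^{i\varphi}t^{-\kappa_j}$ in which $|\arg z|\le\pi/2+\epsilon$ corresponds to a closed subsector of $S_j$. There $\phi_p$ is holomorphic for $|z|\ge X_p=C_0p^\gamma$, where $\gamma=\kappa_j/\kappa_{j+1}<1$. For $A>0$ put
$$b_p(A)=\frac1{2\pi i}\int_{\operatorname{Re}z=X_p}\phi_p\,e^{Az}\frac{dz}{z^2},\qquad B_p=b_1+\dots+b_p.$$
Bending the contour shows that $b_p$ is holomorphic for $|\arg A|<\epsilon$, with $|b_p|\le Ce^{|A|X_p-\rho p}$. Since $\gamma<1$, the sum $b=\sum b_p$ is holomorphic there.

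Move the contour for $B_p$ to $\operatorname{Re}z=C_1p$, where $(H_{j-1})$ applies. This gives $|B_p(A)|\le Ce^{(AC_1-c)p}$. So $b$ vanishes for small $A$, and hence identically. It follows that
$$|B_p(A)|\le\sum_{l>p}|b_l(A)|\le Ce^{-\rho p/2}\qquad\text{for }0<A\le\frac{\rho p}{2X_p}.$$
For all $A>0$ we have $|B_p(A)|\le Ce^{AX_p}$. Laplace inversion now gives
$$|\Phi_p|=\Bigl|z^2\int_0^\infty B_p(A)e^{-Az}dA\Bigr|\le C|z|^2e^{-\rho p/2}\qquad\text{for }\operatorname{Re}z\ge2X_p.$$
Use this bound for $|z|\le C_1p$, and $(H_{j-1})$ for larger $|z|$. Finitely many choices of $\varphi$ prove $(H_j)$.

By $(H_r)$, $f(tx^0,y)=0$ for small $t>0$. Analytic continuation shows that $f$ vanishes for all positive $x$, and therefore on a polysector. ∎
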